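\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Lip}{\mathrm{Lip}}

\title{\bf A Short Proof of Stable Ergodicity of Toral Automorphisms with Two-Dimensional Center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a short proof of the theorem of Argentieri and Ulliana that ergodic automorphisms of $\T^N$ with two-dimensional center are stably ergodic.

The proof uses no KAM theory. It applies to all $\cC^2$ volume preserving diffeomorphisms in a $\cC^1$ neighbourhood of the automorphism, where a $\cC^{22}$ neighbourhood was needed before. The main step is a quantitative minimality criterion, obtained by crossing two curves in a center leaf.
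\end{abstract}

\section{Introduction}

A matrix $A\in GL(N,\Z)$ acts on $\T^N=\R^N/\Z^N$ and preserves volume. This action is ergodic exactly when $A$ has no root of unity among its eigenvalues \cite{Ha}. Grouping the eigenvalues inside, on and outside the unit circle gives an invariant splitting
\[
\R^N=E^s\oplus E^c\oplus E^u .
\]
Hirsch, Pugh and Shub \cite{HPS} asked the following.

\begin{question}\label{q}
If $A$ is ergodic, must every sufficiently small volume preserving smooth perturbation of $A$ be ergodic?
\end{question}

For $E^c=\{0\}$ the answer is yes, by the work of Anosov \cite{An}. In the presence of a center, the usual route to stable ergodicity is accessibility \cite{GPS,PS,BW}. An ergodic automorphism is only essentially accessible, and the difficulty is to show that this weaker property survives perturbation.

Rodriguez Hertz \cite{RH} did this when $\dim E^c=2$ and all powers of $A$ have irreducible characteristic polynomial. His perturbations are small in $\cC^{22}$ for $N=4$, and in $\cC^5$ for $N\geq6$. Argentieri and Ulliana \cite[Theorem 1]{AU} recently obtained stable ergodicity in $\cC^{22}$ for every ergodic $A$ with $\dim E^c=2$. Both proofs end with a KAM linearization, which accounts for the number of derivatives. Both papers raise the problem of lowering that number.

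We prove the theorem of \cite{AU} by a more elementary argument, which gives a stronger statement.

\begin{theorem}\label{main}
Let $A$ be an ergodic linear automorphism of $\T^N$ with $\dim E^c=2$. Every $\cC^2$ volume preserving diffeomorphism that is sufficiently $\cC^1$-close to $A$ is ergodic. In particular, $A$ is stably ergodic in $\cC^r_{\mathrm{vol}}$ for every $r\geq2$, including $r=22$.
\end{theorem}

From dynamics we quote only general theory: invariant foliations, their absolute continuity, and the ergodicity theorem of Burns and Wilkinson. The other tools are the pigeonhole principle, Brouwer's fixed point theorem, interpolation of H\"older norms and Lebesgue's density theorem. Besides KAM theory, we dispense with three further parts of the proof in \cite{AU}: the construction of a pseudo-Anosov subspace, the simple connectedness of saturated open sets, and the theorem of \cite{RV} that accessibility classes are manifolds.

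We close with two comments on scope. The KAM approach also conjugates a non-accessible perturbation to $A$ \cite{RH,Pe}. Ergodicity does not require this, and we do not pursue it. The assumption $\dim E^c=2$ is what makes two curves cross in Lemma \ref{cross}, so our argument does not answer Question \ref{q} for larger centers.

\section{Background and Organization}

\subsection{Partial Hyperbolicity}

The following uniform versions of the usual definitions are enough for us. A diffeomorphism $f$ of a closed Riemannian manifold $M$ is \emph{partially hyperbolic} if there are a continuous invariant splitting $TM=E^s_f\oplus E^c_f\oplus E^u_f$, with $E^s_f$ and $E^u_f$ nonzero, and constants $0<\nu<\theta<1$ such that
\[
\|Df|_{E^s_f}\|<\nu,\qquad \|Df^{-1}|_{E^u_f}\|<\nu,\qquad \|Df^{\pm1}|_{E^c_f}\|<\theta^{-1}.
\]
It is \emph{center bunched} if one can take $\nu<\theta^2$.

The bundles $E^s_f$ and $E^u_f$ are tangent to the stable and unstable foliations. Two points lie in the same \emph{accessibility class} if they are joined by finitely many consecutive arcs, each inside a stable or an unstable leaf. A union of classes is called \emph{$su$-saturated}. The map $f$ is \emph{essentially accessible} if each measurable $su$-saturated set is null or conull.

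\begin{theorem}[{Burns--Wilkinson \cite[Theorem 0.1]{BW}}]\label{bw}
A $\cC^2$ volume preserving diffeomorphism that is partially hyperbolic, center bunched and essentially accessible is ergodic.
\end{theorem}

\subsection{Lifts and Perturbations}

From now on $A$ is as in Theorem \ref{main}. Its eigenvalues of modulus one form a non-real pair $\lambda,\bar\lambda$. We identify $E^c$ with $\CC$ so that $A$ acts on it as multiplication by $\lambda$. Since $\lambda$ has degree at least three (Lemma \ref{dioph}) and $|\det A|=1$, both $E^s$ and $E^u$ are nonzero.

Write $v=v^s+v^c+v^u$ for $v\in\R^N$, and put $E^{cs}=E^c\oplus E^s$, $E^{cu}=E^c\oplus E^u$. Extend the norm of $\CC$ to a Euclidean norm on $\R^N$ for which the splitting is orthogonal and $\|A|_{E^s}\|,\|A^{-1}|_{E^u}\|<\mu$ for some $\mu<1$. We fix the constants
\[
\delta=\frac1{10(N+3)},\qquad \beta=\frac\delta4,\qquad \eta=\frac{|\operatorname{Im}\lambda|}{4},
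\]
and then $\kappa\in(0,\eta]$ with $e^{5\kappa}\leq\mu^{-\beta/6}$. All of them depend only on $A$.

Throughout, $f$ is a $\cC^2$ diffeomorphism in a small $\cC^1$ neighbourhood of $A$, which is specified in subsection \ref{foliations}. As $A-\id$ is invertible, $f$ has a fixed point near $0$. After conjugating by a translation, we can lift $f$ through $\pi:\R^N\to\T^N$ to a map $F=A+G$ with $F(0)=0$, where $G$ is $\Z^N$-periodic and $\cC^1$-small.

The letter $C$ denotes constants that may change from line to line. They may depend on $A$, on $f$, and on a closed disc $\Delta\subset\CC$ when one has been fixed. We write $\|\cdot\|_r$ for the $\cC^r$ norm on $\CC$ or on $\Delta$, so that $\|\cdot\|_{3/2}$ includes the $\frac12$-H\"older constant of the derivative. We will use two cases of the standard interpolation inequality \cite[Appendix A]{Ho}:
\begin{equation}\label{interp}
\|u\|_{3/2}\leq C\|u\|_0^{1/4}\|u\|_2^{3/4},\qquad\qquad \|u\|_1\leq C\|u\|_0^{1/3}\|u\|_{3/2}^{2/3}.
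\end{equation}

\subsection{Plan of Proof and Structure of the Paper}

Holonomies and integer translations generate a group $\cG$ of diffeomorphisms of the center leaf through $0$, which is a plane. By Theorem \ref{bw}, it will be enough to show that $\cG$ acts ergodically on this plane. The first step is the following minimality criterion.

\begin{theorem}\label{minimal}
If a $\cC^2$ diffeomorphism $f$ is sufficiently $\cC^1$-close to $A$, then each of its accessibility classes is dense in $\T^N$.
\end{theorem}

We prove this with a polynomial rate (Proposition \ref{rate}). Close to any $\cG$-orbit we draw a long, almost straight curve. The map $F$ turns such a curve by the angle $\arg\lambda$. We can therefore make the curves of two given orbits cross, and at the crossing the orbits nearly meet.

Two cases remain. If the holonomies depend on the path, the same crossing argument, now at a very small scale, gives an open orbit. Then $\cG$ is transitive. If they do not, $\cG$ is abelian. In that case the polynomial rate and \eqref{interp} give a uniform Lipschitz bound, and ergodicity follows by comparing density points.

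Several ingredients come from earlier work. The maps $T_n$ below, the slow growth of their Lipschitz constants, the division into two cases, and the construction of a long chain with small gaps from one almost-return are due to Rodriguez Hertz \cite[Section 3 and Proposition 4.6]{RH}. From \cite{AU} we take the idea of seeking almost-returns only in the part of $\Z^N$ attached to $\lambda$, and of applying $A$ to them to span $E^c$. The approximation of holonomies in Lemma \ref{hol} is standard; see \cite{PSW,Br,Sa} for general regularity results. Iterating a short path of group elements, as in Proposition \ref{transitive}, goes back to Yamabe \cite{Ya}. The role of bounded derivatives is familiar from Herman's work on the circle \cite{He}. What is new is the use of crossing to get a rate of density, and the use of that rate in place of KAM theory.

Sections \ref{geom} and \ref{alg} contain the geometric and algebraic preliminaries. Theorem \ref{minimal} is proved in section \ref{secmin}, and Theorem \ref{main} in section \ref{secerg}.

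\section{Geometric Preliminaries}\label{geom}

\subsection{Invariant Manifolds and Holonomies}\label{foliations}

We use the following standard consequences of invariant manifold theory \cite[\S\S5--7]{HPS}; for the present setting see also \cite[Section 2 and Appendix B]{RH}. If $f$ is $\cC^1$-close to $A$, it is partially hyperbolic and center bunched. Moreover, $\R^N$ carries foliations $W^*$, for $*=s,c,u,cs,cu$, with these properties.

\begin{itemize}
\item[(W1)] They are invariant under $F$ and under integer translations. The foliations $W^s,W^c$ subfoliate $W^{cs}$, the foliations $W^u,W^c$ subfoliate $W^{cu}$, and $W^c(x)=W^{cs}(x)\cap W^{cu}(x)$.
\item[(W2)] Each leaf $W^*(x)$ is the graph of a $\cC^1$ map $E^*\to(E^*)^\perp$. The Lipschitz constants of these maps are at most $1/2$, and tend to $0$ uniformly as $f\to A$ in $\cC^1$.
\item[(W3)] For center leaves these maps are $\cC^2$. Their oscillation and their second derivatives are bounded independently of the leaf.
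\item[(W4)] Each of $W^s(x)\cap W^{cu}(y)$ and $W^u(x)\cap W^{cs}(y)$ is a single point, which depends continuously on $(x,y)$.
\end{itemize}

The $\cC^2$ bound in (W3) depends on $f$ and need not be small. It holds because $f$ is $\cC^2$ and $2$-normally hyperbolic along its center foliation, the latter being a $\cC^1$-open condition.

\emph{We identify every center leaf with $\CC$ through the coordinate $\xi\mapsto\xi^c$.} Translation by $n\in\Z^N$ then reads $z\mapsto z+n^c$. The map $F:W^c(x)\to W^c(F(x))$ reads $F_x(z)=\lambda z+G(\xi)^c$, where $\xi\in W^c(x)$ has coordinate $z$. We take the $\cC^1$ neighbourhood of $A$ so small that, for all $x$,
\begin{equation}\label{Fx}
\Lip(F_x-\lambda\,\id)\leq\kappa,\qquad \Lip(F_x^{\pm1})\leq e^\kappa,\qquad \|F_x-\lambda\,\id\|_0+\|D^2F_x^{\pm1}\|_0\leq C.
\end{equation}
By (W2) we may also assume that $F$ contracts the Euclidean distance between points of a stable leaf by at least the factor $\mu$, and that $F^{-1}$ does so on unstable leaves. The neighbourhood will not be shrunk again.

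For $x'\in W^s(x)$, the \emph{stable holonomy} $W^c(x)\to W^c(x')$ sends $\xi$ to $W^s(\xi)\cap W^{cu}(x')$. Its inverse is the stable holonomy in the opposite direction. Unstable holonomies are defined symmetrically.

\begin{lemma}\label{hol}
Let $x'\in W^s(x)$ or $x'\in W^u(x)$, and let $h:\CC\to\CC$ be the corresponding holonomy from $W^c(x)$ to $W^c(x')$. Then
\[
\|h-\id\|_{3/2}\leq C(1+|x-x'|)^{\beta/6}.
\]
\end{lemma}

\begin{proof}
We treat the stable case; for the other, replace $F$ by $F^{-1}$. Put $d=1+|x-x'|$. If the holonomy sends $\xi$ to $\xi'$, then (W2) and (W3) give
\[
|\xi-\xi'|\leq2|(\xi-\xi')^s|\leq 2|(x-x')^s|+C\leq Cd.
\]
Let $\Phi_k,\Phi_k':\CC\to\CC$ be the restrictions of $F^k$ to $W^c(x)$ and $W^c(x')$, and set $h_k=(\Phi_k')^{-1}\Phi_k$. Contraction along stable leaves gives $\|\Phi_k'h-\Phi_k\|_0\leq Cd\mu^k$. Hence
\[
\|h-h_k\|_0\leq Cd\mu^ke^{\kappa k}.
\]
Both $\Phi_k$ and $\Phi'_k$ are within $Ck$ of the isometry $\lambda^k\id$, so $\|h_k-\id\|_0\leq Ck$. Since $h_k$ is a composition of $2k$ maps as in \eqref{Fx}, the chain rule gives $\|Dh_k\|_0\leq e^{2\kappa k}$ and $\|D^2h_k\|_0\leq Cke^{4\kappa k}$. Together with \eqref{interp}, these bounds yield
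\[
\|h_k-\id\|_2\leq Ce^{5\kappa k},\qquad \|h_{k+1}-h_k\|_{3/2}\leq C(d\mu^k)^{1/4}e^{5\kappa k}.
\]
Let $l\geq0$ be the least integer with $d\mu^l\leq1$, and write $h=h_l+\sum_{k\geq l}(h_{k+1}-h_k)$. As $\mu^{1/4}e^{5\kappa}<1$, the series converges in $\cC^{3/2}$, and
\[
\|h-\id\|_{3/2}\leq Ce^{5\kappa l}\leq C\mu^{-l\beta/6}\leq Cd^{\beta/6}.\qedhere
\]
\end{proof}

\subsection{The Holonomy Group}

For $y\in\R^N$, define the projection $p_y:\R^N\to W^c(y)$ by
\[
p_y(x)=W^s(x')\cap W^{cu}(y),\qquad\text{where}\quad x'=W^u(x)\cap W^{cs}(y).
\]
It is the identity on $W^c(y)$, and (W1) gives
\begin{equation}\label{equiv}
p_{y+n}(x+n)=p_y(x)+n\quad(n\in\Z^N),\qquad\qquad F\circ p_y=p_{F(y)}\circ F.
\end{equation}
On $W^c(x)$, the map $p_y$ is an unstable holonomy followed by a stable one. By (W2), the distances $|x-x'|$ and $|x'-p_y(x)|$ are at most $C|x-y|$.

For $v\in\R^N$ and $n\in\Z^N$, define maps of $W^c(0)=\CC$ by
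\[
T_{v,n}(z)=p_0\big(p_v(z)+n\big),\qquad\qquad T_n=T_{0,n}.
\]
Thus $T_{v,n}$ is $T_n$ with a detour through the leaf $W^c(v)$. Let $\cG$ be the group generated by all the $T_{v,n}$. By construction, $\pi$ maps each $\cG$-orbit into one accessibility class of $f$. We write
\[
\cT(L)=\{T_{v,n}:|v|+|n|\leq L\}.
\]

\begin{lemma}\label{T}
The maps $T_{v,n}$ are $\cC^1$ diffeomorphisms of $\CC$, and:
\begin{enumerate}
\item[\rm(T1)] $T_0=\id$ and $T_nT_m=T_{-m,\,m+n}$ for $m,n\in\Z^N$;
\item[\rm(T2)] $F_0T_{v,n}F_0^{-1}=T_{F(v),An}$;
\item[\rm(T3)] $\|T_{v,n}-\id-n^c\|_{3/2}+\Lip(T_{v,n}^{-1})\leq C(1+|v|+|n|)^\beta$;
\item[\rm(T4)] $v\mapsto T_{v,n}$ is continuous for $\cC^1$ convergence on compact sets.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{equiv}, $p_{-m}(z)+m=p_0(z+m)=T_m(z)$ for $z\in W^c(0)$, which gives (T1). Property (T2) follows from \eqref{equiv} and $F(x+n)=F(x)+An$.

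For (T3), put $[g]=1+\|g-\id\|_{3/2}$. This quantity is unchanged when $g$ is conjugated by a translation, and the chain rule gives $[g\circ h]\leq C[g][h]^{3/2}$. Now $T_{v,n}^{\pm1}$ is composed of the translation by $\pm n^c$ and four holonomies. Each of these has $[h]\leq C(1+|v|+|n|)^{\beta/6}$ by Lemma \ref{hol}. Since $1+3\cdot\frac32<6$, we obtain (T3).

Finally, $T_{v,n}(z)$ is continuous in $(v,z)$ by (W4). Then (T3) and \eqref{interp} give (T4).
\end{proof}

\begin{lemma}\label{null}
If a compact set $Z\subset W^c(0)$ has zero area, then $p_0^{-1}(Z)$ has zero volume.
\end{lemma}

\begin{proof}
Since $f$ is $\cC^2$, center bunched and dynamically coherent (property (W1)), the stable leaves form a $\cC^1$ foliation of $W^{cs}(0)$ \cite[Theorem B]{PSW}. So the union $Z'$ of the stable leaves through $Z$ is null in $W^{cs}(0)$. The closed set $p_0^{-1}(Z)$ is the union of the unstable leaves through $Z'$. The unstable foliation is absolutely continuous \cite{BP}, meaning that its holonomies between $\cC^1$ transversals preserve null sets. Hence $p_0^{-1}(Z)$ meets every affine subspace $x+E^{cs}$ in a null set, and Fubini's theorem applies.
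\end{proof}

\subsection{Crossing}

Let $w\in\CC\setminus\{0\}$. We say that a continuous curve $\gamma:[-1,1]\to\CC$ \emph{follows} $w$ if
\[
|\gamma(t)-tw|\leq\eta|w|\qquad\text{for all }t.
\]
The next lemma will be used twice, once with $w$ very large and once with $w$ very small.

\begin{lemma}\label{cross}
If $\gamma$ and $\tilde\gamma$ both follow $w$, then the curves $\gamma$ and $F_0\circ\tilde\gamma$ intersect.
\end{lemma}

\begin{proof}
Since $F_0(0)=0$, \eqref{Fx} gives $|F_0(z)-\lambda z|\leq\eta|z|$. Also $|\tilde\gamma(t)|\leq2|w|$. Therefore
\[
\frac{\gamma(s)-F_0(\tilde\gamma(t))}{w}=P(s,t)+Q(s,t),\qquad P(s,t)=s-t\lambda,\qquad |Q(s,t)|\leq4\eta.
\]
Taking imaginary parts of $P$ and of $\bar\lambda P$ shows that $|P(s,t)|\geq4\eta\max\{|s|,|t|\}$. So $P:\R^2\to\CC$ is a real linear isomorphism, and $-P^{-1}\circ Q$ maps $[-1,1]^2$ into itself. By Brouwer's theorem it has a fixed point, and there $P+Q=0$.
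\end{proof}

\section{Algebraic Preliminaries}\label{alg}

The only arithmetic we need is a case of Liouville's inequality. It plays the role of the Diophantine lemmas of \cite{Ka,RH}.

\begin{lemma}\label{dioph}
The algebraic integer $\lambda$ has degree at least three. If $q\in\Z[t]$ is nonzero, of degree at most two, and with coefficients of modulus at most $R$, then
\[
|q(\lambda)|\geq C^{-1}R^{-N}.
\]
\end{lemma}

\begin{proof}
The number $\lambda$ is not real. If it had degree two, its minimal polynomial would be $t^2-bt+1$ with $b=2\operatorname{Re}\lambda\in\{-1,0,1\}$, and $\lambda$ would be a root of unity. So its degree is at least three, and $q(\lambda)\neq0$. The product of the numbers $q(\lambda')$, over the at most $N$ conjugates $\lambda'$ of $\lambda$, is then a nonzero integer. Each factor has modulus at most $CR$, and the bound follows.
\end{proof}

\section{Proof of the Minimality Criterion}\label{secmin}

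We prove the following quantitative statement.

\begin{proposition}\label{rate}
For every closed disc $\Delta\subset\CC$ there is $C$ with the following property. For all $x,y\in\Delta$ and $\rho\geq1$, there are $T,T'\in\cT(C\rho)$ such that
\[
|(T')^{-1}T(x)-y|\leq C\rho^{-\delta}.
\]
In particular, every $\cG$-orbit is dense in $\CC$.
\end{proposition}

Theorem \ref{minimal} follows at once. Indeed, the accessibility class of $\pi(\xi)$ contains $\pi(p_0^{-1}(O))$, where $O$ is the orbit of $p_0(\xi)$. The set $p_0^{-1}(O)$ is dense, because $p_0$ maps each center leaf homeomorphically onto $W^c(0)$.

\begin{proof}
By changing $C$, we may assume that $\rho=R^{N+3}$, where $R$ is an integer larger than a threshold depending only on $f$ and $\Delta$. Then
\[
R^{-1/5}=\rho^{-2\delta}\qquad\text{and}\qquad\rho^\beta\leq R.
\]
Put $\tilde y=F_0^{-1}(y)$.

\medskip
\noindent\emph{Step 1: a common almost-return for $x$ and $\tilde y$.}
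Fix once and for all $a\in\Z^N$ with $a^c\neq0$. There are $R^3$ quadratic polynomials $q$ with coefficients in $\{1,\dots,R\}$. To each of them attach $m=q(A)a$, so that $|m|\leq CR$. By (T3),
\[
\big(T_m(x),\;T_m(\tilde y)-T_m(x)\big)\in B(0,CR)\times B(0,CR^\beta)\subset\CC^2.
\]
This product can be covered by $CR^{2+2\beta+4/5}$ cubes of side $R^{-1/5}$. That is fewer than $R^3$ cubes when $R$ is large. So two distinct polynomials $q,q'$, with vectors $m,m'$, give points in the same cube:
\begin{equation}\label{return}
|T_m(z)-T_{m'}(z)|\leq C\rho^{-2\delta}\qquad\text{for }z\in\{x,\tilde y\}.
\end{equation}
Set $n=m'-m$. Then $|n|\leq CR$ and $n^c=(q'-q)(\lambda)\,a^c$, so $|n^c|\geq C^{-1}R^{-N}$ by Lemma \ref{dioph}. Put
\[
K=\lceil R^2/|n^c|\rceil,\qquad w=Kn^c .
\]
Then $|w|\geq R^2$ and $K|n|\leq C\rho$.

\medskip
\noindent\emph{Step 2: two long curves.}
For $z\in\{x,\tilde y\}$ we define a curve $\gamma_z:[-K,K]\to\CC$. On $[k,k+1]$, with $k$ an integer, it runs through three arcs:
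\[
T_{m+kn}(z)\ \longrightarrow\ T_{kn}T_m(z)\ \longrightarrow\ T_{kn}T_{m'}(z)\ \longrightarrow\ T_{m'+kn}(z).
\]
The first arc is $T_{-sm,\,m+kn}(z)$, with $s$ going from $0$ to $1$. The second is a straight segment. The third is $T_{-sm',\,m'+kn}(z)$, with $s$ going from $1$ to $0$. By (T1), the endpoints are as displayed. Since $m'+kn=m+(k+1)n$, the curve $\gamma_z$ is continuous.

The first and third arcs consist of points $T(z)$ with $T\in\cT(C\rho)$. By \eqref{return} and (T3), applied to $T_{kn}$, the segment has length at most $C\rho^{\beta-2\delta}$. Hence
\begin{equation}\label{near}
\text{each point of $\gamma_z$ is within $C\rho^{\beta-2\delta}$ of $T(z)$ for some $T\in\cT(C\rho)$.}
\end{equation}
By (T3) again, the first and third arcs stay within $|z|+CR+C\rho^\beta\leq CR$ of $kn^c$. By convexity, so does the segment. Thus $|\gamma_z(t)-tn^c|\leq CR$ for all $t$. As $|w|\geq R^2$, the curve $t\mapsto\gamma_z(Kt)$ follows $w$ when $R$ is large.

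\medskip
\noindent\emph{Step 3: crossing.}
By Lemma \ref{cross}, $\gamma_x$ meets $F_0\circ\gamma_{\tilde y}$. By \eqref{near}, there are $T,\tilde T\in\cT(C\rho)$ with
\[
|T(x)-F_0\tilde TF_0^{-1}(y)|\leq C\rho^{\beta-2\delta}.
\]
By (T2) and $|F(v)|\leq C|v|$, the map $T'=F_0\tilde TF_0^{-1}$ belongs to $\cT(C\rho)$. Its inverse is $C\rho^\beta$-Lipschitz, so
\[
|(T')^{-1}T(x)-y|\leq C\rho^{2\beta-2\delta}\leq C\rho^{-\delta}.\qedhere
\]
\end{proof}

\section{Proof of Stable Ergodicity}\label{secerg}

We distinguish two cases, according to whether $T_{v,n}$ depends on the detour $v$.

\subsection{The Accessible Case}

\begin{proposition}\label{transitive}
If $T_{v,n}\neq T_n$ for some $v$ and $n$, then $\cG$ acts transitively on $\CC$.
\end{proposition}

\begin{proof}
All orbits are dense, so it suffices to show that the orbit of $0$ contains a neighbourhood of $0$.

We first find a path in $\cG$ that moves $0$. By density of the orbit of $0$, there is $b\in\cG$ with $T_{v,n}b(0)\neq T_nb(0)$. Put $\varphi_t=T_{tv,n}b$ for $t\in[0,1]$, and let $t_0<1$ be the last time at which $\varphi_t(0)=\varphi_0(0)$. The maps
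\[
g_t=\varphi_{t_0}^{-1}\varphi_{t_0+t}\in\cG,\qquad 0\leq t\leq1-t_0,
\]
satisfy $g_0=\id$ and $g_t(0)\neq0$ for $t>0$. By (T4), they vary continuously in $\cC^1$ on compact sets.

There are arbitrarily small $\tau>0$ such that $|g_t(0)|\leq|g_\tau(0)|$ for all $t\in[0,\tau]$: take a point where $|g_t(0)|$ is maximal on a short initial interval. For such $\tau$ write $u=g_\tau(0)$, and consider the rescaled diffeomorphism $\zeta\mapsto g_\tau(u\zeta)/u$. It sends $0$ to $1$, and its derivative tends to the identity uniformly on compact sets as $\tau\to0$. So for each $k\in\Z$, its $k$-th iterate tends to $\zeta\mapsto\zeta+k$ uniformly on compact sets. Fix an integer $K\geq3/\eta$, and then fix $\tau$ so small that
\[
|g_\tau^k(\zeta)-\zeta-ku|<|u|\qquad\text{whenever }|\zeta|\leq|u|\text{ and }|k|\leq K.
\]

For $z\in\CC$, define a continuous curve $\gamma_z:[-K,K]\to\CC$ inside the orbit of $z$ by
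\[
\gamma_z(k+s)=g_\tau^k\,g_{s\tau}(z),\qquad k=-K,\dots,K-1,\quad s\in[0,1].
\]
Taking $\zeta=g_{s\tau}(0)$ above, we get $|\gamma_0(t)-tu|<3|u|$ for all $t$. By compactness, the same inequality holds for $\gamma_z$ when $z$ is near $0$. For these $z$, the curve $t\mapsto\gamma_z(Kt)$ follows $Ku$. By Lemma \ref{cross}, $\gamma_z$ meets $F_0\circ\gamma_0$. The latter curve lies in the orbit of $0$, by (T2) and $F_0(0)=0$. Hence $z$ lies in that orbit too.
\end{proof}

\subsection{The Abelian Case}

In this subsection we assume that $T_{v,n}=T_n$ for all $v$ and $n$. By (T1), we then have $T_nT_m=T_{n+m}$. Proposition \ref{rate} now says that, for $x,y\in\Delta$ and every integer $j\geq0$,
\begin{equation}\label{abrate}
\text{there is $m\in\Z^N$ with }\ |m|\leq C2^j\ \text{ and }\ |T_m(x)-y|\leq C2^{-j\delta}.
\end{equation}
The next lemma takes the place of KAM theory. The point is that two of the maps $T_n$ that are close at one point are close along its orbit, and hence on all of $\Delta$.

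\begin{lemma}\label{lip}
For every closed disc $\Delta$ there is $L$ such that $T_n$ is $L$-Lipschitz on $\Delta$ whenever $T_n(\Delta)\cap\Delta\neq\emptyset$.
\end{lemma}

\begin{proof}
Suppose that $x\in\Delta$ and $y=T_n(x)\in\Delta$. By \eqref{abrate}, choose $n_j\in\Z^N$, $j\geq0$, with
\[
|n_j|\leq C2^j,\qquad |T_{n_j}(x)-y|\leq C2^{-j\delta}.
\]
We can and do take $n_j=n$ as soon as $2^j\geq|n|$. No constant here depends on $n$, $x$ or $y$.

Fix $j$ and $z\in\Delta$. By \eqref{abrate} again, choose $m$ with $|m|\leq C2^j$ and $|T_m(x)-z|\leq C2^{-j\delta}$. For $i\in\{j,j+1\}$, commutativity and (T3) give
\[
|T_{n_i}(z)-T_m(y)|\leq|T_{n_i}(z)-T_{n_i}T_m(x)|+|T_mT_{n_i}(x)-T_m(y)|\leq C2^{j(\beta-\delta)}.
\]
So on $\Delta$ the difference $u_j=T_{n_{j+1}}-T_{n_j}$ satisfies $\|u_j\|_0\leq C2^{j(\beta-\delta)}$. Its derivative is controlled by (T3), so that $\|u_j\|_{3/2}\leq C2^{j\beta}$. By \eqref{interp},
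\[
\|u_j\|_1\leq C2^{j(\beta-\delta/3)}=C2^{-j\delta/12}.
\]
Since $T_n=T_{n_0}+\sum_{j\geq0}u_j$ and $|n_0|\leq C$, the derivative of $T_n$ is bounded on $\Delta$ independently of $n$.
\end{proof}

\begin{proposition}\label{abelian}
If $S,S'\subset\CC$ are measurable sets of positive area, then $T_n(S)\cap S'\neq\emptyset$ for some $n\in\Z^N$.
\end{proposition}

\begin{proof}
Suppose not. Let $x$ and $y$ be Lebesgue density points of $S$ and $S'$, and let $\Delta$ contain both in its interior. For small $r>0$, use \eqref{abrate} to choose $n$ with $|T_n(x)-y|<r$. By Lemma \ref{lip}, both $T_n$ and $T_{-n}=T_n^{-1}$ are $L$-Lipschitz on $\Delta$. Hence $T_n^{-1}(B(y,r))\subset B(x,2Lr)\subset\Delta$, and so
\[
S'\cap B(y,r)\subset T_n\big(B(x,2Lr)\setminus S\big).
\]
The right side has area at most $L^2\operatorname{area}(B(x,2Lr)\setminus S)=o(r^2)$ as $r\to0$. This contradicts the choice of $y$.
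\end{proof}

\subsection{Conclusion of the Proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $E\subset\T^N$ is measurable and $su$-saturated, and neither null nor conull. Put $V=\pi^{-1}(E)$. Choose compact sets $X\subset V$ and $X'\subset\R^N\setminus V$ of positive volume. By Lemma \ref{null}, the compact sets $S=p_0(X)$ and $S'=p_0(X')$ have positive area. By Proposition \ref{transitive} or Proposition \ref{abelian}, whichever applies, $g(S)$ meets $S'$ for some $g\in\cG$.

On the other hand, neither $p_0$ nor $g$ changes the accessibility class of the projection of a point to $\T^N$. So $g(S)\subset V$ and $S'\cap V=\emptyset$, a contradiction.

Thus $f$ is essentially accessible. If it preserves volume, it is ergodic by Theorem \ref{bw}.
\end{proof}

\end{document}
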